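\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vp}{\varpi}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\id}{\mathbf 1}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Orb}{Orb}
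\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
\title{Arithmetic transfer and local heights at newform level for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic transfer identity for $U(n)\times U(n+1)$ when one factor has hyperspecial level and the other has newform level of arbitrary depth. We then bound the Frobenius weights of the corresponding regular integral models. Under two auxiliary hypotheses, this gives a formula for the local heights of Gan--Gross--Prasad cycles at inert places where one representation is unramified and the other has arbitrary conductor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime, $F$ is a $p$-adic field with uniformizer $\vp$ and $q$ residue classes, and $E$ is its unramified quadratic extension. Suppose that a hermitian space $V$ over $E$ contains a lattice $\Lambda=\Lambda_0\oplus O_Ee$ with $\Lambda_0$ self-dual and $(e,e)=\vp^c$. The newforms of \cite{AOY,Dang} are defined by means of the groups
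\[K^c(V)=\{g\in U(V):(g-1)\Lambda^\vee\subset\Lambda\}.\]

Let $n\ge1$ and $V_{n+1}=V_n\oplus Ee$ with $(e,e)=\vp^c$. We consider two kinds of level $K_n\times K_{n+1}\subset U(V_n)\times U(V_{n+1})$.
\begin{itemize}
\item[(I)] Here $c\ge1$, $K_n$ is the stabilizer of a self-dual lattice $\Lambda_0\subset V_n$, and $K_{n+1}=K^c(V_{n+1})$.
\item[(II)] Here $c\ge0$, $K_{n+1}$ is the stabilizer of a self-dual lattice in which $e$ is primitive, and $K_n=K_{n+1}\cap U(V_n)=K^c(V_n)$.
\end{itemize}
In Section \ref{s:at} we attach to each level a morphism $\cM_n\to\cM_{n+1}$ of regular models of Rapoport--Zink spaces, and an explicit function $f'_c$ on $S_{n+1}=\{\gamma\in\GL_{n+1}(E):\gamma\bar\gamma=1\}$. Let $\V_n$ be the hermitian space of dimension $n$ not isomorphic to $V_n$, and let $\V_{n+1}=\V_n\oplus Ee$. The group $U(\V_{n+1})$ acts on $\cM_{n+1}$. If $\Delta$ is the graph of $\cM_n\to\cM_{n+1}$, we put
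\[\Int_c(g)=\chi\big(\cM_n\times\cM_{n+1},\ \cO_\Delta\Lt\cO_{(1\times g)\Delta}\big).\]

\begin{thm}\label{t:at}
Consider a level of kind \textup{(I)} or \textup{(II)}, and let $\gamma\in S_{n+1}$ be regular semisimple.
\begin{enumerate}
\item[(a)] If $\gamma$ matches $g\in U(V_{n+1})$, then $\Orb(\gamma,f'_c,0)=\Orb(g,\id_{K_{n+1}})$.
\item[(b)] If $\gamma$ matches $g\in U(\V_{n+1})$, then $\Orb(\gamma,f'_c,0)=0$ and
\[\partial\Orb(\gamma,f'_c)=-\Int_c(g)\log q.\]
\end{enumerate}
\end{thm}

In case (I), the assertions at $s=0$ are the transfer statement of Dang \cite{Dang}, who assumed $q>n$ and used it to evaluate the Ichino--Ikeda character on newforms. The formula for the derivative is its arithmetic counterpart.

Identities of this type are the local input to W.~Zhang's approach \cite{Zh12} to the arithmetic Gan--Gross--Prasad conjecture \cite{GGP}. The case $c=0$ is the arithmetic fundamental lemma \cite{Zh21,MZ,ZZ}, to which we reduce the theorem. Rapoport, Smithling and Zhang \cite{RSZ18} formulated the almost self-dual case, and Z.~Zhang \cite{ZZ} treated maximal parahoric levels. Li, Rapoport and Zhang \cite{LRZ} proved case (II) for $c=1$, with a different test function. For ramified $E/F$, see \cite{LMZ}. All these levels have depth zero. Beyond Shimura curves \cite{YZZ}, we know of no earlier identity for diagonal cycles at a non-split place with levels of unbounded depth.

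A local height differs from an intersection number on a model by a vertical term. Our second main result shows that this term vanishes for our models. To state it, let $\sE/\sF$ be a CM extension with $\sF\ne\Q$ and $p$ unramified in $\sE$. Let $v\mid p$ be an inert place with $\sF_v=F=\Q_p$ and $\sE_v=E$. Let $\sV_{n+1}=\sV_n\oplus\sE e$, where $(e,e)$ is totally positive and $\sV_n$ has signature $(n-1,1)$ at one real place and $(n,0)$ at the others. Let $\sV'_n$ be the totally positive space that agrees with $\sV_n$ at all finite places except $v$, and let $\sV'_{n+1}=\sV'_n\oplus\sE e$.

Put $G=U(\sV_n)\times U(\sV_{n+1})$ and embed $H=U(\sV_n)$ diagonally. Let $K=K_n\times K_{n+1}\subset G(\A_f)$ be a factorizable level with $K_n\subset K_{n+1}$, sufficiently small away from $p$, and of kind (I) or (II) at $v$. At the other places above $p$, we require that $(e,e)$ be a unit and that both factors be stabilizers of self-dual lattices. The Shimura variety of $G$ has dimension $2n-1$ and carries the diagonal cycle, of codimension $n$. Let $Z(f)$ be the translate of this cycle by $f\in\mathcal H=C_c^\infty(K^p\backslash G(\A_f^p)/K^p)$. We call $(f_1,f_2)$ a \emph{regular pair} if there is a place at which $g_1g_2^{-1}$ is regular semisimple, relative to $H\times H$, for all $g_i$ in the support of $f_i$.

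Fix a split place $v_0\nmid p$. Let $\T$ be the algebra generated by the Bernstein center at $v_0$ and the spherical Hecke algebras outside a finite set of places. This set contains $v_0$, the places above $p$, and the places where the data ramify. We call an automorphic representation \emph{relevant} if it contributes to cohomology with constant coefficients and its base change to each general linear factor is cuspidal. Write $\langle\ ,\ \rangle_v$ for Beilinson's local index, normalized as in Section \ref{s:ht}.

\begin{thm}\label{t:ht}
Let $\pi=\pi_n\boxtimes\pi_{n+1}$ be a relevant representation of $G(\A)$ with $\pi^K\neq0$. Assume that $\pi_{n+1}$ in case \textup{(I)}, or $\pi_n$ in case \textup{(II)}, is supercuspidal at $v_0$. Then there is $T\in\T$, acting as the identity on $\pi^K$, such that for every regular pair $f_1,f_2\in T*\mathcal H$ the local index is defined and
\[\langle Z(f_1),Z(f_2)\rangle_v\,\log q=-\sum_{g}\partial\Orb(\gamma_g,f'_c)\,\Orb(g,f_1*f_2^\vee).\]
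Here $g$ runs over the regular semisimple $U(\sV'_n)(\sF)$-orbits in $U(\sV'_{n+1})(\sF)$, and $\gamma_g\in S_{n+1}$ matches $g$ at $v$.
\end{thm}

\begin{rmk}
The right side is the term indexed by $v$ in the derivative of the Jacquet--Rallis trace formula. Disegni and Zhang \cite{DZ} need such an identity at each inert place for their $p$-adic height formula, and they assume that both conductors there are at most $1$. Theorem \ref{t:ht} has no bound on the conductor. Every distinguished representation with one spherical factor has a test vector at one of our levels (Proposition \ref{p:all}).
\end{rmk}

\begin{rmk}
We do not treat places where both factors ramify, and we claim no global height formula. The hypothesis at $v_0$ serves to avoid endoscopy. The hypothesis $\sF_v=\Q_p$ lets us use classical Dieudonn\'e theory. Theorem \ref{t:at} needs neither.
\end{rmk}

The vertical term is controlled by the next theorem. Let $\sV$ be a hermitian space of dimension $N$, with signature $(N-1,1)$ at one real place and $(N,0)$ at the others. In Section \ref{s:models} we define a regular projective model $\cD$ of its Shimura variety with level $K^c$ at $v$.

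\begin{thm}\label{t:wt}
Let $\pi$ be a relevant representation of $U(\sV)(\A)$ that is supercuspidal at $v_0$ and has a nonzero $K^c$-fixed vector at $v$. Let $\m\subset\T$ be its maximal ideal. Then every Frobenius weight of $H^*(\cD_{\bar k},\Ql)_\m$ is at most $N-1$.
\end{thm}

Several ideas are borrowed. The realization of a non-self-dual level as a special cycle in a larger space appears in \cite{Mad,Zhu2}. Difference divisors and their regularity are due to Terstiege \cite{Ter} and Zhu \cite{Zhu}. The map $g\mapsto(h,u)$ below is a variant of the relative Cayley maps of \cite{Zh21,ZZ}, and case (II) follows the pattern of \cite{LRZ}. The use of Hecke operators to remove vertical terms comes from Li and Liu \cite{LL}. The point count and the weight argument are modeled on \cite{Kot92,HT,TY}.

Section \ref{s:not} fixes conventions. Section \ref{s:at} proves Theorem \ref{t:at}, Section \ref{s:wt} proves Theorem \ref{t:wt}, and Section \ref{s:ht} combines them. The logical structure is as follows.
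\[\left.\begin{array}{l}
\text{Theorem \ref{t:afl}, Lemmas \ref{l:diff}--\ref{l:an}}\ \Longrightarrow\ \text{Theorem \ref{t:at}}\\
\text{Lemmas \ref{l:par} and \ref{l:test}, Proposition \ref{p:count}}\ \Longrightarrow\ \text{Theorem \ref{t:wt}}
\end{array}\right\}\Longrightarrow\ \text{Theorem \ref{t:ht}}.\]

\section{Notations and measures}\label{s:not}

\subsection{Notations}
Let $\nu$ be the valuation with $\nu(\vp)=1$, and let $\breve O$ be the completed maximal unramified extension of $O_F$. Hermitian forms are linear in the first variable, and sums of hermitian spaces are orthogonal. A space $V$ is \emph{split} if it contains a self-dual lattice, that is, if $\nu(\det V)$ is even. Every unit of $F$ is a norm, so we may rescale a vector to change its norm by any unit.

Let $\Lambda^\sharp$ be a self-dual lattice of rank at least $2$. Let $w\in\Lambda^\sharp$ be primitive with $(w,w)=-\vp^c$, and put $V=w^\perp$. Splitting off a self-dual plane through $w$, we find $e\in V$ with $(e,e)=\vp^c$ and
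\begin{equation}\label{e:glue}
\Lambda^\sharp=\Lambda_0\oplus\Lambda_1,\qquad\Lambda_1=O_Ew+O_Ee',\qquad e'=\vp^{-c}(e+w).
\end{equation}
Here $(e',e)=1$, $(e',w)=-1$ and $\Lambda^\sharp\cap V=\Lambda_0\oplus O_Ee$. It follows that $U(V)$ acts transitively on the self-dual lattices in which $w$ is primitive, with stabilizer $K^c(V)$.

We fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb C$. Cohomology has coefficients in $\Ql$, and a trace on $H^*$ means an alternating sum. We put $f^\vee(g)=f(g^{-1})$. All global hypotheses are stable under $\pi\mapsto\pi^\vee$, so the choice between $f$ and $f^\vee$ in the definition of Hecke actions is immaterial.

\subsection{Measures}
Locally, $\GL_n(O_F)$ and $K_n\subset U(V_n)$ have volume $1$. Globally, $K^v$ and $K_n^v$ have volume $1$. We identify $G(\A_f^v)$ with the corresponding group for $\sV'_n,\sV'_{n+1}$. For $f\in\mathcal H$, extended by the unit element at the other places above $p$, we put
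\[\Orb(g,f)=\int_{H(\A_f^v)^2}f\big(h_1^{-1}(1,g)h_2\big)\,dh_1\,dh_2.\]
In Section \ref{s:wt}, $O_\gamma$ denotes an ordinary orbital integral. There we give isomorphic centralizers the same measure.

\section{An explicit arithmetic transfer statement}\label{s:at}

\subsection{Orbital integrals and test functions}
Let $e_0$ and $e_0^*$ be the last standard column and row vectors of size $n+1$. A matrix is \emph{regular semisimple} if both are cyclic for it. We view elements of $U(V_{n+1})$ and $U(\V_{n+1})$ as matrices, using a basis of $V_n$ or $\V_n$ followed by $e$. Two regular semisimple matrices \emph{match} if they are conjugate under $\GL_n(E)$. Put
\begin{align*}
\Orb(g,f)&=\int_{U(V_n)}f(x^{-1}gx)\,dx,\\
\Orb(\gamma,f',s)&=(-1)^{\nu(\det(e_0^*\gamma^i)_{0\le i\le n})}\int_{\GL_n(F)}f'(x^{-1}\gamma x)(-q^s)^{\nu(\det x)}\,dx,
\end{align*}
and let $\partial\Orb$ be the derivative at $s=0$.

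We also need the semi-Lie version. Let $y=(\gamma,u_1,u_2)$, where $\gamma\in S_m$, and $u_1$ and $u_2$ are a column and a row over $F$, both cyclic for $\gamma$. Put
\[\Orb(y,s)=(-1)^{\nu(\det(u_2\gamma^i)_{0\le i<m})}\sum_L(-q^s)^{\nu(L)}.\]
The sum is over the lattices $L\subset F^m$ with $\gamma L_E=L_E$, $u_1\in L$ and $u_2L\subset O_F$. Here $L_E=L\otimes O_E$ and $\nu(xO_F^m)=\nu(\det x)$. For a hermitian space $V$ of dimension $m$, we say that $y$ matches $(h,u)\in U(V)\times V$ if $\gamma$ and $h$ have the same characteristic polynomial and $u_2\gamma^iu_1=(h^iu,u)$ for all $i$.

In case (I), let $f'_c$ be the characteristic function of the set of $\gamma\in S_{n+1}$ with integral entries and $\gamma e_0\equiv e_0\pmod{\vp^c}$. This is the function used in \cite{Dang}.

In case (II), consider the lattices $L\subset F^{n+1}$ with $\vp^ce_0\in L$ and $e_0^*L\subset O_F$. They form finitely many $\GL_n(F)$-orbits. Choose representatives $L_i$ with $\nu(L_i)=0$, and let $\Gamma_i\subset\GL_n(F)$ be their stabilizers. Put
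\[\varphi_c=\sum_i\vol(\Gamma_i)^{-1}\id_{\{\gamma\,:\,\gamma L_{i,E}=L_{i,E}\}},\qquad f'_c=\varphi_c-\varphi_{c-2}.\]
Note that $\varphi_c=0$ for $c<0$. By construction,
\begin{equation}\label{e:phi}
\Orb(\gamma,\varphi_c,s)=\Orb((\gamma,\vp^ce_0,e_0^*),s).
\end{equation}

\subsection{Rapoport--Zink spaces and difference divisors}
Let $\cN_m$ be the Rapoport--Zink space of principally polarized strict formal $O_F$-modules with $O_E$-action of signature $(1,m-1)$. It is formally smooth over $\breve O$ of relative dimension $m-1$. Let $\bar{\mathcal E}$ be the canonical object of signature $(0,1)$. The quasi-homomorphisms from $\bar{\mathcal E}$ to the framing object form the non-split hermitian space $\W_m$ of dimension $m$, and $U(\W_m)$ acts on $\cN_m$. We use three standard facts \cite{KR,LZ}.
\begin{itemize}
\item[(Z1)] For $x\ne0$, the locus $\cZ(x)$ where $x$ is a homomorphism is a Cartier divisor, possibly empty. It is flat over $\breve O$ if $m\ge2$. We have $g\cZ(x)=\cZ(gx)$.
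\item[(Z2)] On $\cZ(x)\cap\cZ(y)$, the operator $(\cdot,y)x$ is an endomorphism of the universal object. The intersection is empty unless $(x,y)\in O_E$.
\item[(Z3)] If $\W_{m+k}=\W_m\oplus\Lambda\otimes F$ with $\Lambda$ self-dual, then the locus where all elements of $\Lambda$ are homomorphisms is $\cN_m$. For $x\in\W_m$ and $y\in\Lambda$, the divisor $\cZ(x+y)$ restricts to $\cZ(x)$ on $\cN_m$.
\end{itemize}
Let $\Gamma_h\subset\cN_m\times\cN_m$ be the graph of $h\in U(\W_m)$. If $u$ is cyclic for $h$, then $\cZ(u)$ meets the fixed locus of $h$ in a proper scheme, and we put
\[\Int(h,u)=\chi\big(\cO_{\Gamma_1}\Lt\cO_{\Gamma_h}\Lt\cO_{\cN_m\times\cZ(u)}\big).\]

\begin{thm}[semi-Lie fundamental lemmas]\label{t:afl}
Let $y$ match $(h,u)\in U(V)\times V$. If $V$ is split, then $\Orb(y,0)$ is the number of self-dual lattices that contain $u$ and are stable under $h$. If $V=\W_m$, then $\Orb(y,0)=0$ and $\partial\Orb(y)=-\Int(h,u)\log q$.
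\end{thm}

The values at $s=0$ are due to \cite{Yun,BP21}, and the derivative to \cite{Zh21,MZ,ZZ}. For all odd $p$, the last identity is the self-dual case of \cite[Theorem 1.4]{ZZ}. Our normalization is the transpose of the one used there.

Let $X$ be a closed point of $\cN_m$ with $m\geq2$. If $F=\Q_p$, we also allow a $p$-divisible group with the same structures that is not supersingular. Let $R$ be the universal deformation ring of $X$, and let $w:\bar{\mathcal E}\to X$ be a nonzero homomorphism. Let $\theta_w\in R$ be an equation of the locus where $w$ deforms. Put $\theta_{w/\vp}=1$ if $w/\vp$ is not a homomorphism.

For $F=\Q_p$ we use the following notation. Let $M$ be the $O_E$-eigenspace of the covariant Dieudonn\'e module of $X$ whose image in $\operatorname{Lie}X$ has rank one. Let $M'\subset M$ be the kernel of this map, and let $\tau$ be $p^{-1}$ times the square of Frobenius. Both $M'$ and $\tau M'$ have colength one in $M$. Quasi-homomorphisms from $\bar{\mathcal E}$ are the $\tau$-fixed vectors in $M[1/p]$, and homomorphisms are those lying in $M'$ \cite[\S3]{KR}.

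\begin{lem}[\cite{Ter,Zhu}]\label{l:diff}
We have $\theta_w=\theta_{w/\vp}\,\delta_w$, where $(\delta_w,\theta_{w/\vp})=(\vp,\theta_{w/\vp})$ and $R/(\delta_w)$ is regular.
\end{lem}

\begin{proof}
We recall the proof, since we need it at points that are not supersingular. Write $\theta'=\theta_{w/\vp}$. If $\theta'$ is not a unit, apply Grothendieck--Messing theory to $R/(\theta'^2)\to R/(\theta')$. The obstruction to lifting $w$ is $\vp$ times the obstruction to lifting $w/\vp$. Hence $(\theta_w,\theta'^2)=(\vp\theta',\theta'^2)$, which gives the factorization and the equality of ideals.

For regularity it suffices to find a lift of $X$ to $\breve O$ at which $\nu(\delta_w)=1$. We do this for $F=\Q_p$, and refer to \cite{Zhu} for general $F$. Lifts correspond to kernels of linear forms $\lambda:M\to\breve O$ with $\lambda^{-1}(p\breve O)=M'$. At such a lift, $\nu(\theta_x)=\nu(\lambda(x))$ for every homomorphism $x$. If $w/p\in M'$, choose $\lambda$ with $\lambda(w)\neq0$. If $w/p\in M\setminus M'$, any $\lambda$ works. If $w\notin pM$, change $\lambda$ by $p$ times a linear form so that $\nu(\lambda(w))=1$.
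\end{proof}

Thus the difference divisor $\cD(w)=\cZ(w)-\cZ(w/\vp)$ is regular. On its generic fiber, $w$ is a primitive vector in a self-dual Tate module. By \eqref{e:glue}, it is therefore a model of level $K^c$, where $c=\nu((w,w))$.

In case (II) we have $\V_{n+1}=\W_{n+1}$. We take $\cM_{n+1}=\cN_{n+1}$ and $\cM_n=\cD(e)$.

In case (I) we have $\V_n=\W_n$. Write $\W_{n+2}=\V_{n+1}\oplus Ew$ with $(w,w)=-\vp^c$, and define $e'$ and $\Lambda_1$ as in \eqref{e:glue}. We take
\[\cM_{n+1}=\cD(w)\subset\cN_{n+2},\qquad\cM_n=\cN_n=\cZ(w)\cap\cZ(e').\]
Since $(e',w)=-1$, the divisor $\cZ(e')$ does not meet $\cZ(w/\vp)$. So $\cN_n$ is a Cartier divisor in $\cD(w)$.

\subsection{Proof of Theorem \ref{t:at}}
We begin with case (I). For $g$ in $U(V_{n+1})$ or $U(\V_{n+1})$, write $g=\left(\begin{smallmatrix}a&b\\ b'&d\end{smallmatrix}\right)$, so that $ge=b+de$. Suppose that $d\equiv1\pmod{\vp^c}$. Then $1+d$ is a unit, and we put
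\[h=a-\frac{bb'}{1+d},\qquad u=\vp^{-c}b.\]
For $x\perp e$ and $t=-b'(x)/(1+d)$, we have
\begin{equation}\label{e:h}
g(x+te)=hx-te,\qquad(hx,u)=(1+\bar d)\,t.
\end{equation}
The first identity is immediate and shows that $h$ is unitary. The second follows by pairing the first with $ge$. If $g$ is regular semisimple, then $u$ is cyclic for $h$.

\begin{lem}\label{l:geo}
Let $g\in U(\V_{n+1})$ be regular semisimple. If $d\not\equiv1\pmod{\vp^c}$, then $\Int_c(g)=0$. Otherwise $\Int_c(g)=\Int(h,u)$.
\end{lem}

\begin{proof}
We have $g\cN_n=\cZ(w)\cap\cZ(ge')$ and
\[ge'=u+e'+\vp^{-c}(d-1)e.\]
The vector $e$ is primitive in $\Lambda_1$. By (Z2) and (Z3), $\cN_n\cap g\cN_n$ is empty unless $d\equiv1\pmod{\vp^c}$, and in that case it equals $\cZ(u)\subset\cN_n$.

Assume this congruence, and extend $h$ by the identity on $e$ and $w$. We claim that
\[gh^{-1}=1-\frac{(\cdot,u)}{1+\bar d}\big(\vp^cu+(1+d)e\big)+(\cdot,e)\big(u+\vp^{-c}(d-1)e\big).\]
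This is clear on $e$ and $w$. On $hx$ with $x\in\V_n$, it follows from \eqref{e:h}, since $gx=hx-t(b+(1+d)e)$. By (Z2), the right side and its adjoint are endomorphisms of the universal object over $\cN_n\cap g\cN_n$. So $gh^{-1}$ is an automorphism of that object. In other words, $g^{-1}$ and $h^{-1}$ restrict to the same morphism on $\cZ(u)\subset\cN_n$.

Consider the Cartier divisor $\mathcal P=\cN_n\times\cN_n$ in $\cN_n\times\cD(w)$. It contains $\Delta$, and
\[(1\times g)\Delta\cap\mathcal P=\{(g^{-1}z,z):z\in\cZ(u)\}=\Gamma_h\cap(\cN_n\times\cZ(u)).\]
Both intersections are intersections of a regular formal scheme with a Cartier divisor, and have the expected dimension. Hence they have no higher Tor, and
\[\cO_\Delta\Lt\cO_{(1\times g)\Delta}=\cO_{\Gamma_1}\Lt_{\cO_{\mathcal P}}\cO_{(1\times g)\Delta\cap\mathcal P}=\cO_{\Gamma_1}\Lt\cO_{\Gamma_h}\Lt\cO_{\cN_n\times\cZ(u)}.\qedhere\]
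\end{proof}

\begin{lem}\label{l:an}
Let $\gamma$ match $g$, with $d\equiv1\pmod{\vp^c}$. If the characteristic polynomial of $h$ is not integral, then $\Orb(\gamma,f'_c,s)=0$. Otherwise there is a triple $y$ matching $(h,u)$ with $\Orb(\gamma,f'_c,s)=\Orb(y,s)$.
\end{lem}

\begin{proof}
Write $\gamma=\left(\begin{smallmatrix}A&B\\ C&d\end{smallmatrix}\right)$ and $\gamma_0=A-BC/(1+d)$. The triples $(\gamma_0,B,C)$ and $(h,b,b')$ are conjugate. As in \eqref{e:h}, $\gamma(x,t)=(x',-t)$ holds for some $t$ if and only if $x'=\gamma_0x$. Since $\gamma^{-1}=\bar\gamma$, this gives $\gamma_0\in S_n$.

The integral $\Orb(\gamma,f'_c,s)$ is a weighted count of the lattices $L\subset F^n$ with $\vp^{-c}B\in L_E$, $CL_E\subset O_E$ and $AL_E\subset L_E$. Given the first two conditions, the third is equivalent to $\gamma_0L_E=L_E$. This proves the first assertion.

Now suppose that $R=O_E[\gamma_0]$ is finite over $O_E$. It is stable under conjugation of matrix entries. By Hilbert's Theorem 90 for this semi-local ring, there is $\rho\in R^\times$ with $\rho=-\gamma_0\bar\rho$. Expanding $\gamma\bar\gamma=\bar\gamma\gamma=1$ gives
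\[\gamma_0\bar B=-\frac{1+\bar d}{1+d}B,\qquad\bar C\gamma_0=-\frac{1+\bar d}{1+d}C.\]
Therefore the vectors
\[u_1=\vp^{-c}(1+d)^{-1}\rho^{-1}B,\qquad u_2=(1+\bar d)C\bar\rho\]
have entries in $F$. By \eqref{e:h},
\[u_2\gamma_0^iu_1=-\vp^{-c}\,\frac{1+\bar d}{1+d}\,C\gamma_0^{i-1}B=(h^iu,u).\]
So $y=(\gamma_0,u_1,u_2)$ matches $(h,u)$. A $\gamma_0$-stable lattice is an $R$-module, so the two orbital integrals count the same lattices. Their signs agree as well. Indeed, row operations give
\[\det(e_0^*\gamma^i)_{0\le i\le n}=\pm\det(CA^i)_{0\le i<n}=\pm\det(C\gamma_0^i)_{0\le i<n},\]
and this differs from $\det(u_2\gamma_0^i)_{0\le i<n}$ by a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:at}]
\emph{Case} (I). Matching elements have the same entry $d$. If $d\not\equiv1\pmod{\vp^c}$, every term vanishes. Assume the congruence. By \eqref{e:h}, an element $g\in U(V_{n+1})$ lies in the group $K^c$ attached to $\Lambda_0\oplus O_Ee$ if and only if $u\in\Lambda_0$ and $h\Lambda_0=\Lambda_0$. So $\Orb(g,\id_{K_{n+1}})$ counts such self-dual lattices $\Lambda_0$. If the characteristic polynomial of $h$ is not integral, then $h$ fixes no lattice and no point of $\cN_n$, and again every term vanishes. Otherwise, apply Lemmas \ref{l:geo} and \ref{l:an} and Theorem \ref{t:afl}.

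\emph{Case} (II). The triple $(\gamma,\vp^ce_0,e_0^*)$ matches $(g,e)$, and $(\gamma,\vp^{c-2}e_0,e_0^*)$ matches $(g,e/\vp)$. By \eqref{e:glue}, $\Orb(g,\id_{K_{n+1}})$ counts the $g$-stable self-dual lattices that contain $e$ but not $e/\vp$. The assertions at $s=0$ now follow from \eqref{e:phi} and Theorem \ref{t:afl}.

For the derivative, note that $\Delta$ and $(1\times g)\Delta$ are the proper intersections of $\Gamma_1$ and $\Gamma_g$ with $\cD(e)\times\cN_{n+1}$. So $\Int_c(g)$ is given by the formula for $\Int(g,e)$ with $\cD(e)$ in place of $\cZ(e)$. The kernel of $\cO_{\cZ(e)}\to\cO_{\cD(e)}$ is an invertible $\cO_{\cZ(e/\vp)}$-module. By Lemma \ref{l:diff} it maps onto $\vp\cO_{\cZ(e/\vp)}$, which is free of rank one by flatness. We obtain an exact sequence
\[0\to\cO_{\cZ(e/\vp)}\to\cO_{\cZ(e)}\to\cO_{\cD(e)}\to0.\]
Hence $\Int_c(g)=\Int(g,e)-\Int(g,e/\vp)$, and we conclude by \eqref{e:phi} and Theorem \ref{t:afl}.
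\end{proof}

\section{Calculation of Frobenius weights}\label{s:wt}

From now on $F=\Q_p$ and $\vp=p$.

\subsection{Integral models}\label{s:models}
Let $\sV$ be as in Theorem \ref{t:wt}, with self-dual lattices at the places above $p$ other than $v$. Put $V=\sV_v$, and let $\sV'$ be the totally positive space that agrees with $\sV$ at all finite places except $v$. Let $\phi_0:\sE\to\overline\Q\subset\mathbb C$ lie over the indefinite place. Choose $\overline\Q\to\overline\Q_p$ so that $\phi_0$ induces $v$, and a CM type $\Phi$ containing $\phi_0$.

Let $\cO$ be the ring of integers of a finite unramified extension of $E$ over which there is an abelian scheme $A_0$ with CM by $O_{\sE}$ of type $\Phi$, with a prime-to-$p$ polarization. Let $k$ be its residue field, of size $Q=p^{2\kappa}$, and let $\Fr$ be the Frobenius over $k$.

If $V$ is split, the Shimura variety with self-dual level at $p$ has a smooth projective model $\cS(\sV)$ over $\cO$. It is the fiber over $A_0$ of the model of \cite[\S4.1]{RSZ20}. It classifies, up to prime-to-$p$ quasi-isogeny, abelian schemes $A$ with
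\begin{itemize}
\item an action of $O_{\sE}\otimes\Z_{(p)}$ with the signature of $\sV$;
\item a compatible prime-to-$p$ polarization;
\item a $K^p$-orbit of isometries $\eta$ from $\sV\otimes\A_f^p$ to the adelic Tate module of $\Hom_{\sE}(A_0,A)$.
\end{itemize}
At a place $u\mid p$ other than $v$, $A[u^\infty]$ is the tensor product of $A_0[u^\infty]$ with an \'etale local system of self-dual lattices. Such places therefore behave like places prime to $p$.

In general, let $c\equiv\nu(\det V)\pmod 2$. Put $\sV^\sharp=\sV\oplus\sE w$, where $(w,w)$ is totally positive, has valuation $c$ at $v$, and is a unit at the other places above $p$. For sufficiently small $K^p\subset U(\sV)(\A_f^p)$, let $\cZ$ classify the objects $A$ as above for $\sV^\sharp$, together with $x\in\Hom_{O_{\sE}}(A_0,A)\otimes\Z_{(p)}$ and a $K^p$-orbit of isometries $\eta$ with $\eta(w)=x$. This is a Kudla--Rapoport divisor. It is finite and unramified over $\cS(\sV^\sharp)$, flat over $\cO$, and \'etale locally Cartier \cite[\S7]{Zh21}.

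Let $\cZ'\subset\cZ$ be the locus where $x$ kills $A_0[v]$. Let $\cD\subset\cZ$ be defined by the annihilator of the ideal of $\cZ'$. By Serre--Tate theory, the complete local rings of $\cD$ are the rings $R/(\delta_w)$ of Lemma \ref{l:diff}. So $\cD$ is regular, flat and projective of relative dimension $N-1$, and $\cD_k$ and $\cZ_k$ have the same underlying space. By \eqref{e:glue}, the generic fiber of $\cD$ is the Shimura variety of $U(\sV)$ with level $K^c(V)$ at $v$. Hecke operators away from $p$ act by finite \'etale correspondences.

We also use the basic uniformization of $\cS(\sV^\sharp)$ \cite[\S8]{RSZ20}. With Witt's theorem, it identifies the completion of $\cZ_{\breve O}$ along its supersingular locus with
\begin{equation}\label{e:unif}
U(\sV')(\sF)\backslash\big(\cZ(w)\times U(\sV)(\A_f^v)/K^v\big).
\end{equation}
The same holds for $\cD$, with $\cD(w)$ in place of $\cZ(w)$.

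\subsection{Base change and newforms}
We use the following consequence of \cite{Mok,KMSW} and of the temperedness theorem of \cite{Car}.

\begin{thm}\label{t:bc}
Let $\pi$ be a relevant representation of $U(\sV)(\A)$. Let $\pi'$ be an automorphic representation of $U(\sV)$ or $U(\sV')$ with the same Satake parameters at almost all places. Then at every place, $\pi'$ is tempered and has the same $L$-parameter as $\pi$.
\end{thm}

By Matsushima's formula, the $\m$-part of the cohomology of the Shimura variety is therefore concentrated in degree $N-1$.

The next lemma is implicit in \cite[\S5]{Dang}.

\begin{lem}\label{l:par}
Let $V$ be a hermitian space over $E$ of even dimension $N$. Let $\sigma$ be an irreducible tempered representation of $U(V)$ of conductor $c(\sigma)$. Suppose that $\sigma$ has a nonzero vector fixed by a hyperspecial subgroup of $U(W)$, for some nondegenerate hyperplane $W$. Then $c(\sigma)\equiv\nu(\det V)\pmod2$.
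\end{lem}

\begin{proof}
The Plancherel formula for $U(W)$ gives an unramified tempered $\sigma'$ with $\Hom_{U(W)}(\sigma\otimes\sigma',\mathbb C)\ne0$; see the proof of \cite[Lemma 5.2]{Dang}. Let $\rho$ be the tensor product of the two parameters. Let $\psi$ be a character of $E/F$ of conductor $O_E$. The local Gan--Gross--Prasad conjecture \cite{GGP,BP15} gives $\epsilon(\frac12,\rho,\psi)=(-1)^{\nu(\det V)}$. The twist of $\rho$ by the unramified quadratic character is conjugate-orthogonal, so its root number is $1$ \cite[Proposition 5.2]{GGP}. This twist multiplies the root number by $(-1)^{(N-1)c(\sigma)}$, and $N-1$ is odd.
\end{proof}

\subsection{Counting points}
Let $X$, $M$ and $\tau$ be as in Section \ref{s:at}, with $X$ not supersingular. The following description goes back to \cite{BW}.

\begin{lem}\label{l:iso}
The nonzero slopes of $\tau$ are $\pm1/r$, each with multiplicity $r$, for some $r\ge1$. The $p$-divisible groups of the same type with a structure-preserving quasi-isogeny to $X$ correspond bijectively to
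\[\Z\times\{\text{self-dual lattices in }\Hom_{O_E}(\bar{\mathcal E},X)\otimes\Q\}.\]
The second coordinate is the lattice of homomorphisms from $\bar{\mathcal E}$. The operator $\tau$ shifts the first coordinate by $1$ and fixes the second.
\end{lem}

\begin{proof}
The Hodge slopes of $(M,\tau)$ are $(-1,0,\dots,0,1)$. The Newton polygon lies above the Hodge polygon, has integral break points, and is symmetric. This gives the slopes, and shows that the break points lie on the Hodge polygon. By \cite[Theorem 1.6.1]{Katz}, $M=M_-\oplus M_0\oplus M_+$ according to the sign of the slope. Here $\tau M_0=M_0$, and $\tau M_+$ has colength one in $M_+$. The $\tau$-stable lattices in the simple isocrystal $M_+[1/p]$ are the $\tau^iM_+$ with $i\in\Z$. The polarization determines $M_-$ from $M_+$, and it requires exactly that $M_0^{\tau=1}$ be self-dual.
\end{proof}

Let $Y^0\subset\cZ_{\bar k}$ be the supersingular locus. For $r\geq 1$, let $Y^r$ be the Newton stratum with slopes $\pm1/r$. Suppose that $Y^r$ is not empty. The slope zero part then contains $w$ and is split. It therefore has the form $V_r\oplus Ew$, where $V$ is the sum of $V_r$ and $r$ hyperbolic planes.

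The self-dual lattices in $V_r\oplus Ew$ that contain $w$ form finitely many $U(V_r)$-orbits. Let $J_i$ be the stabilizers of a set of representatives, and put $\psi_r=\sum_i\vol(J_i)^{-1}\id_{J_i}$. Let $\mathbf M=\GL_r(E)\times U(V_r)$ be the corresponding Levi subgroup of $U(V)$.

\begin{lem}\label{l:test}
There are functions $\phi_j\in C_c^\infty(U(V))$, for $j\ge1$, with the following properties.
\begin{enumerate}
\item[(a)] Let $\gamma$ have distinct eigenvalues. Then $O_\gamma(\phi_j)=0$ unless $\gamma$ is conjugate to an element $(\gamma_1,\gamma_2)\in\mathbf M$ such that $E_1=E[\gamma_1]$ is a field, $\nu(\det\gamma_1)=\kappa j$, and $\gamma_2$ is compact. In that case
\begin{equation}\label{e:loc}
O_\gamma(\phi_j)=\frac{f(E_1/E)}{\vol(O_{E_1}^\times)}\,O_{\gamma_2}(\psi_r),
\end{equation}
where $f(E_1/E)$ is the residue degree.
\item[(b)] There is a compact open subgroup $K'_v$, independent of $j$, such that $\tr\sigma(\phi_j)=0$ for every irreducible $\sigma$ with $\sigma^{K'_v}=0$.
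\item[(c)] If $\sigma$ is irreducible and tempered, then $\tr\sigma(\phi_j)=O(Q^{j(N-r)/2})$ as $j\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\epsilon$ be the pullback to $\GL_r(E)$ of the Euler--Poincar\'e function of $\mathrm{PGL}_r(E)$ \cite[Theorem 2]{Kot88}. It is supported on elements that are compact modulo the center. Its regular orbital integrals vanish at non-elliptic elements. At an elliptic $\gamma_1$ they equal a constant times $\vol(E_1^\times/E^\times)^{-1}$. We scale $\epsilon$ so that they equal $f(E_1/E)/\vol(O_{E_1}^\times)$. Let $\epsilon_i$ be the restriction of $\epsilon$ to the set where $\nu\circ\det=i$.

Let $\mathbf M^+$ be the open set of $(\gamma_1,\gamma_2)\in\mathbf M$ such that the eigenvalues of $\gamma_1$ have positive valuation and those of $\gamma_2$ are units. It contains the support of $\epsilon_{\kappa j}\otimes\psi_r$. Conjugation defines an open embedding $U(V)\times^{\mathbf M}\mathbf M^+\to U(V)$. Let $\phi_j$ be the push-forward of $\alpha\otimes\epsilon_{\kappa j}\otimes\psi_r$, where $\alpha\in C_c^\infty(U(V))$ has integral $1$. This gives (a).

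Let $\mathbf P$ be the parabolic subgroup whose unipotent radical is contracted by $\mathbf M^+$. On the support of $\epsilon_{\kappa j}\otimes\psi_r$, its modulus character is $|\det\gamma_1|_E^{N-r}=Q^{-j(N-r)}$. The Weyl integration formula and Casselman's character identity \cite{Cas} give
\[\tr\sigma(\phi_j)=Q^{j(N-r)/2}\,\tr r_{\mathbf P}(\sigma)(\epsilon_{\kappa j}\otimes\psi_r),\]
where $r_{\mathbf P}$ is the normalized Jacquet module. All the functions $\epsilon_i\otimes\psi_r$ are bi-invariant under one open subgroup, so (b) follows from Jacquet's lemma. Finally, $\epsilon_{i+r}$ is the translate of $\epsilon_i$ by the scalar $p\in\GL_r(E)$. For tempered $\sigma$, Casselman's criterion says that the eigenvalues of this scalar on $r_{\mathbf P}(\sigma)$ have absolute value at most $1$. This proves (c).
\end{proof}

Write $H^*(\Sh)$ for the cohomology of the complex Shimura varieties of $U(\sV)$, in the limit over the level at $v$.

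\begin{prop}\label{p:count}
Let $f$ be a Hecke operator for $U(\sV)$ away from $p$. Assume that at some place $v_1$, all elements of its support have distinct eigenvalues. Assume also that $O_\gamma(f)=0$ whenever $\gamma$ is regular and not elliptic at $v_0$. Then for all large $j$,
\[\tr\big(\Fr^j\times f\mid H_c^*(Y^r)\big)=\frac1N\tr\big(f\otimes\phi_j\mid H^*(\Sh)\big).\]
\end{prop}

\begin{proof}
\emph{The complex side.} A regular element of $U(\sV)(\sF)$ that is elliptic at infinity fixes exactly one point of the ball, namely its negative eigenline, and the fixed point has index $1$. The Lefschetz formula therefore gives
\begin{equation}\label{e:c0}
\tr(f\otimes\phi_j\mid H^*(\Sh))=\sum_\gamma\vol\big(L^1(\sF)\backslash L^1(\A_f)\big)\,O_\gamma(f)\,O_\gamma(\phi_j).
\end{equation}
The sum is over the conjugacy classes of such elements, $L=\sE[\gamma]$, and $L^1$ is the norm one torus of $L$.

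For a nonzero term, the conditions at $v_0$ and $v_1$ show that $L$ is a field of degree $N$ over $\sE$. It is a CM field, and $\bar\gamma=\gamma^{-1}$. By Lemma \ref{l:test}(a), the pair $(L,\gamma)$ also has the following property.
\begin{itemize}
\item[$(*)$] There is exactly one place $\fw$ of $L$ above $v$ at which $\gamma$ has positive valuation. Moreover $[L_\fw:E]=r$ and $\nu(N_{L_\fw/E}\gamma)=\kappa j$.
\end{itemize}
Fix such a pair. The corresponding conjugacy classes are the isomorphism classes of one-dimensional hermitian $L$-spaces $\xi$ whose trace form is isomorphic to $\sV$. Each $\xi$ is negative at exactly one of the $N$ embeddings $\iota:L\to\mathbb C$ that extend $\phi_0$. Let $\Xi_\iota$ be the set of those negative at $\iota$.

The term of $\xi$ in \eqref{e:c0} depends only on its localizations at the finite places. The space $\xi$ is determined by its local invariants, and these are subject only to the product formula. Changing two archimedean signs therefore gives a bijection $\Xi_\iota\to\Xi_{\iota'}$ that preserves the terms. So the contribution of $(L,\gamma)$ to \eqref{e:c0} is $N$ times that of any one set $\Xi_\iota$.

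\emph{The special fiber.} For large $j$, the trace on $H_c^*(Y^r)$ is the weighted number of fixed points \cite{Fuj}. A point $(A,x)$ determines an isogeny decomposition $A\sim B\times A_0$, where $B$ is the complement of $x$. Let $I$ be the group of self-quasi-isogenies of $B$ that preserve the $\sE$-action and the polarization. The points with a given $B$ form the set
\[I(\sF)\backslash\big(X_v\times U(\sV)(\A_f^v)/K^v\big).\]
By Lemma \ref{l:iso}, $X_v$ is the product of $\Z$ and the set of self-dual lattices in $V_r\oplus Ew$ that contain $w$.

Let $\pi_0\in\sE$ be the Frobenius of $A_0$. The relative Frobenius of $A$, divided by $\pi_0$, preserves the polarization, $x$, and all level structures away from $v$. At $v$ it changes $M$ into $\tau^{\pm\kappa}M$, with a sign that depends only on conventions. So $\Fr$ preserves the isogeny class and acts only on the factor $\Z$, as a shift by $\pm\kappa$.

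The usual count of fixed points \cite[\S16]{Kot92} is thus a sum over the classes of pairs $(B,\gamma)$ with $\gamma\in I(\sF)$. Since $\gamma$ is unitary for a positive involution, it is semisimple and generates a CM algebra $L$. As before, $L$ is a field of degree $N$ over $\sE$ for every nonzero term. Then $B$ has CM by $L$, $\operatorname{End}^0_L(B)=L$, and the centralizer of $\gamma$ is $L^1$. The term of $(B,\gamma)$ is
\[\vol\big(L^1(\sF)\backslash L^1(\A_f)\big)\,O_\gamma(f)\sum_{z}\vol(\operatorname{Stab}z)^{-1},\]
where $z$ runs over the $L^1(F)$-orbits in $\{z\in X_v:\gamma z=\Fr^jz\}$.

If this set is not empty, then $\gamma$ shifts $\Z$ by $\pm\kappa j$ and is compact on $V_r$. The parts of nonzero slope are simple, so $(*)$ holds, and they correspond to $\fw$ and $\bar\fw$. The group $L_\fw^\times$ has $f(L_\fw/E)$ orbits on $\Z$, with stabilizer $O_{L_\fw}^\times$. Hence the sum over $z$ is the right side of \eqref{e:loc}, where $\gamma_2$ is the action of $\gamma$ on $V_r=\Hom_{O_E}(\bar{\mathcal E},B[v^\infty])\otimes\Q$. This expression is invariant under $\gamma\mapsto\gamma^{-1}$, so conventions about inverses do not affect the total.

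\emph{Comparison.} Fix $(L,\gamma)$ satisfying $(*)$. The slopes of $B$ are $\frac12\pm\frac1{2r}$ at $\fw$ and $\bar\fw$, in an order fixed by the sign above. At all other places of $L$ above $p$ they are those of $A_0$. By Honda--Tate theory \cite{Tate}, these slopes determine $B$ up to $L$-linear isogeny.

Take the CM type of $L$ induced from $\Phi$, and exchange one embedding $\iota$ above $\phi_0$ with its conjugate. Choose $\iota$ to induce the appropriate one of $\fw$ and $\bar\fw$. By the Shimura--Taniyama formula, an abelian variety $\tilde B$ of this type reduces to one with exactly the slopes above.

The $L$-compatible polarizations of $\tilde B$ and of $B$ are both torsors under the totally positive elements of the maximal real subfield of $L$. So reduction identifies them, and it identifies their isomorphism classes. These classes correspond to the hermitian $L$-lines
\[\xi=\Hom_{\sE}\big(H_1(A_0,\Q),H_1(\tilde B,\Q)\big)\]
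that are negative exactly at $\iota$. If the polarized variety $B$ occurs in $Y^r$, then $\xi$ is isomorphic to $\sV$ away from $v$. By the product formula, $\xi\in\Xi_\iota$. Conversely, if $\xi\in\Xi_\iota$, then $\tilde B\times A_0$ is isogenous to a point of $\cZ(\overline\Q)$, and this point reduces into $Y^r$.

Away from $v$, the Tate modules of $B$ and $\tilde B$ agree. At $v$, the part of $\tilde B[v^\infty]$ away from $\fw$ and $\bar\fw$ has the induced CM type. It is therefore isogenous to a power of $A_0[v^\infty]$, and the corresponding summand of $\xi_v$ is $\Hom_{O_E}(\bar{\mathcal E},B[v^\infty])\otimes\Q$, compatibly with $\gamma$ and the forms. So the term of $(B,\gamma)$ equals the term of $\xi$ in \eqref{e:c0}. The contribution of $(L,\gamma)$ to the fixed point count is thus that of the single set $\Xi_\iota$.
\end{proof}

\subsection{Proof of Theorem \ref{t:wt}}
We show that weights larger than $N-1$ cannot cancel in the Euler characteristic, and then that they do not occur in it.

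\emph{Step 1: purity above degree $N$.} Consider the exact sequence
\[H^i_{\cD_{\bar k}}(\cD_{\breve O})\to H^i(\cD_{\bar k})\to H^i(\cD_{\breve O}[1/p]).\]
Inertia has $\ell$-cohomological dimension one. So by Theorem \ref{t:bc}, the $\m$-part of the last term vanishes for $i>N$. Since $\cD$ is regular of dimension $N$, absolute purity identifies the first term with $H^{2N-i}(\cD_{\bar k})^\vee(-N)$, whose weights are at least $i$. By Deligne's theorem, the weights of the middle term are at most $i$. Hence $H^i(\cD_{\bar k})_\m$ is pure of weight $i$ for $i>N$.

It follows that a weight $i\ge N$ can occur only in degree $i$. It therefore suffices to prove that
\begin{equation}\label{e:bd}
\tr\big(\Fr^j\mid H^*(\cD_{\bar k})_\m\big)=O(Q^{j(N-1)/2})\qquad(j\to\infty).
\end{equation}

\emph{Step 2: the test function.} Choose a split place $v_1\nmid p$, $v_1\ne v_0$, where the level is hyperspecial. Replace the level there by an Iwahori subgroup $J$, and remove $v_1$ from $\T$. This only enlarges the $\m$-part, so it is enough to prove the theorem after this change.

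Let $U$ be the Hecke operator of $JzJ$, where $z$ is diagonal with strictly decreasing valuations. The operator $U$ is invertible, and $U^i$ is supported on $Jz^iJ$. For $i\geq1$, the elements of this set have eigenvalues of distinct valuations. Choose a polynomial $f_{v_1}$ in $U$, without constant term, that acts as the identity on $H^*(\cD_{\bar k})$.

Choose $T\in\T$ that acts as the projector onto the $\m$-part on $H^*(\cD_{\bar k})$, on $H^*(Y^0)$, and on $H^*(\Sh)^{K'_v}$. Here $K'_v$ is as in Lemma \ref{l:test}(b), for all $r$ at once. We may multiply $T$ by the idempotent of the supercuspidal Bernstein component of $\pi_{v_0}$. Then $f=Tf_{v_1}$ satisfies both hypotheses of Proposition \ref{p:count}. The left side of \eqref{e:bd} is the sum over $r\geq0$ of the traces of $\Fr^j\times f$ on $H_c^*(Y^r)$.

\emph{Step 3: the strata with $r\ge1$.} By Proposition \ref{p:count} and Lemma \ref{l:test}(b), the trace on $H_c^*(Y^r)$ is a finite linear combination of traces $\tr\pi'_v(\phi_j)$, with coefficients independent of $j$. Only representations $\pi'$ belonging to $\m$ occur. They are tempered by Theorem \ref{t:bc}. By Lemma \ref{l:test}(c), the trace is $O(Q^{j(N-r)/2})$.

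\emph{Step 4: the supersingular locus.} The reduced scheme of $\cZ(w)\subset\cN_{N+1}$ is a union of irreducible Deligne--Lusztig varieties \cite{VW}, \cite[\S4]{KR}. They are indexed by the lattices $\Lambda\subset\W_{N+1}$ with $w\in\Lambda$ and $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. The variety indexed by $\Lambda$ has dimension $(\dim\Lambda^\vee/\Lambda-1)/2$. So $\dim Y^0\le N/2$. The weights of $H^*(Y^0)$ are therefore at most $N-1$, except on $H^N(Y^0)$ when $N$ is even.

Let $N$ be even. The space $H^N(Y^0)$ has a basis indexed by the components of dimension $N/2$, and these come from the lattices with $\Lambda=p\Lambda^\vee$. Suppose that $H^N(Y^0)_\m\ne0$. By \eqref{e:unif}, there is an automorphic representation $\pi'$ of $U(\sV')$ belonging to $\m$ such that $\pi'_v$ has a vector fixed by the stabilizer of such a lattice. This lattice becomes self-dual when the form is divided by $p$. By \eqref{e:glue}, its stabilizer in $U(\sV'_v)$ contains a hyperspecial subgroup of the unitary group of a hyperplane.

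Lemma \ref{l:par} now applies to both $\pi'_v$ and $\pi_v$. They have the same conductor by Theorem \ref{t:bc}. So $\nu(\det\sV'_v)\equiv\nu(\det\sV_v)\pmod2$, contrary to the definition of $\sV'$. Thus $H^N(Y^0)_\m=0$, and the trace on $H^*(Y^0)$ is $O(Q^{j(N-1)/2})$. This proves \eqref{e:bd} and the theorem.\qed

\section{Local heights}\label{s:ht}

\subsection{Proof of Theorem \ref{t:ht}}
We normalize Beilinson's index \cite{Bei} by the valuation of $\cO[1/p]$ and extend it bilinearly. We use the following comparison \cite[Appendix B]{LL}.

\begin{thm}\label{t:bei}
Let $\cX$ be a regular, flat, projective $\cO$-scheme of dimension $2n$. Let $C_1$ and $C_2$ be cycles of codimension $n$ on $\cX$ with disjoint generic fibers. If their classes in $H^{2n}(\cX,\Ql(n))$ vanish, then the local index of their generic fibers is defined and equals the intersection number $C_1\cdot C_2$.
\end{thm}

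In case (II), take $\sV=\sV_n$ and $w=e$. Let $\mathcal Y_n=\cD$ and $\mathcal Y_{n+1}=\cS(\sV_{n+1})$, with the natural map $\mathcal Y_n\to\mathcal Y_{n+1}$.

In case (I), take $\sV=\sV_{n+1}$, and let $\mathcal Y_n=\cS(\sV_n)$ and $\mathcal Y_{n+1}=\cD$. Choose a self-dual $O_{\sE}\otimes\Z_{(p)}$-lattice $\Lambda_1\subset\sE e\oplus\sE w$ in which $w$ is primitive. Then $A\mapsto A\times(A_0\otimes\Lambda_1)$, with the homomorphism $w$, defines a map $\mathcal Y_n\to\mathcal Y_{n+1}$.

In both cases $\cX=\mathcal Y_n\times_\cO\mathcal Y_{n+1}$ is regular, since one factor is smooth. The graph of $\mathcal Y_n\to\mathcal Y_{n+1}$ extends the diagonal cycle. Its image under the correspondence $z\mapsto\sum_{g\in G(\A_f^p)/K^p}f(g)\,zg$ is an extension $\cZ(f)$ of $Z(f)$.

\emph{Vanishing of the classes.} Let $\m$ be the maximal ideal of $\pi$. The $\m$-part of the cohomology of the smooth factor lies in the middle degree, by Theorem \ref{t:bc}. By Theorem \ref{t:wt} and the K\"unneth formula, all weights of $H^*(\cX_{\bar k})_\m$ are at most $2n-1$. So $1$ is not an eigenvalue of $\Fr$ on $H^*(\cX_{\bar k},\Ql(n))_\m$. Proper base change and the Hochschild--Serre sequence give
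\[H^{2n}(\cX,\Ql(n))_\m=0.\]
Choose $T\equiv1\pmod\m$ that annihilates $H^{2n}(\cX,\Ql(n))$. Then the class of $\cZ(f)$ vanishes for every $f\in T*\mathcal H$.

\emph{The intersection number.} The rest follows the semi-global computation of \cite[\S8]{RSZ20}. Let $(f_1,f_2)$ be a regular pair. A geometric point common to $\cZ(f_1)$ and $\cZ(f_2)$ gives an abelian variety $B$, belonging to a point of $\mathcal Y_n$, and a unitary quasi-automorphism $g$ of $B\times A_0$. This element is regular semisimple at some place. So the quasi-homomorphisms $e,ge,\dots,g^ne$ from $A_0$ are linearly independent, and $B\times A_0$ is isogenous to $A_0^{n+1}$. The signature rules this out in characteristic zero, and in characteristic $p$ the point is supersingular. Hence the generic fibers are disjoint, and we may compute the intersection on the completion along the supersingular locus.

Let $G'\supset H'$ be the groups attached to $\sV'_n$ and $\sV'_{n+1}$. By \eqref{e:unif}, this completion is
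\[G'(\sF)\backslash\big(\cM_n\times\cM_{n+1}\times G(\A_f^v)/K^v\big).\]
The pullback of $\cZ(f)$ to the covering space is
\[\sum_{g\in G'(\sF)/H'(\sF)}\ \sum_{h\in H(\A_f^v)/K_n^v}\ \sum_{x\in G(\A_f^v)/K^v}f(h^{-1}g^{-1}x)\;g\Delta\times\{x\}.\]
We intersect two such cycles and divide by $G'(\sF)$. Only regular semisimple double cosets of $H'(\sF)$ contribute, and their stabilizers are trivial. They are represented by the elements $(1,g)$, with $g$ as in the theorem. Therefore
\[\cZ(f_1)\cdot\cZ(f_2)=\sum_g\Int_c(g)\,\Orb(g,f_1*f_2^\vee).\]
The theorem now follows from Theorem \ref{t:bei} and Theorem \ref{t:at}(b).\qed

\subsection{Test vectors}
Finally, we check that our levels detect every distinguished representation with a spherical factor.

\begin{prop}\label{p:all}
Let $\sigma_n\boxtimes\sigma_{n+1}$ be an irreducible representation of $U(V_n)\times U(V_{n+1})$ with a nonzero $U(V_n)$-invariant linear form $\lambda$. Suppose that one factor has a nonzero vector $\phi$ fixed by the stabilizer of a self-dual lattice. Then, after scaling $e$, the form $\lambda$ is nonzero on the vectors fixed by a level of kind \textup{(I)} or \textup{(II)}.
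\end{prop}

\begin{proof}
Suppose that $\phi\in\sigma_n$, and let $K_n$ be the stabilizer of the lattice. Since $\phi$ generates $\sigma_n$, the form $\lambda(\phi\otimes\cdot)$ is nonzero. It is $K_n$-invariant, so it is nonzero on some $K_n$-fixed vector $\phi'$. As $e$ is replaced by $\vp^ie$ with $i\to\infty$, the compact groups $K^c(V_{n+1})$ decrease to $K_n$. So one of them fixes $\phi'$.

Suppose instead that $\phi\in\sigma_{n+1}$. Then $\lambda(\cdot\otimes g\phi)\neq0$ for some $g\in U(V_{n+1})$. The vector $g\phi$ is fixed by the stabilizer $K_{n+1}$ of another self-dual lattice. Scale $e$ to be primitive in that lattice. The form $\lambda(\cdot\otimes g\phi)$ is invariant under $K_{n+1}\cap U(V_n)$, so it is nonzero on a vector fixed by this group.
\end{proof}

In case (I), for tempered representations and $q>n$, the level with $c$ equal to the conductor of $\sigma_{n+1}$ already works. The value of the local character there is given by \cite[Theorem 1.2]{Dang}.

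\end{document}
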